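\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\rest}{\mathord{\restriction}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{que}[thm]{Question}

\title[On homomorphisms into Maharam algebras]{On homomorphisms into Maharam algebras and the Prikry problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct in ZFC an atomless Maharam algebra with no proper atomless complete subalgebra. Thus there is a Borel ccc forcing notion which adds a real of minimal degree. It adds neither Cohen nor random reals, so Prikry's question, whether consistently every non-trivial ccc forcing adds one of these reals, has a negative answer. In fact we obtain continuum many such algebras, no two of which have isomorphic non-zero principal ideals, and so the ccc forcing notions have no basis of size less than $\mathfrak{c}$. We also show that a pointwise convergent sequence of homomorphisms from an algebra with the interpolation property into one of these algebras converges uniformly. The construction is a self-contained variant of Talagrand's solution of Maharam's problem.
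\end{abstract}

\maketitle

\section{Introduction}

A complete Boolean algebra $\B$ is often studied through the algebras which can be mapped into it. In the language of forcing, a homomorphism from $\A$ into $\B$ is a name for an ultrafilter on $\A$, a homomorphism from the Cantor algebra is a name for a real, and the complete subalgebras of $\B$ describe the intermediate extensions. Borodulin-Nadzieja and Sobota \cite{BNS} developed this point of view for measure algebras, comparing metric and algebraic convergence of homomorphisms in connection with the Efimov problem. Both kinds of convergence make sense whenever $\B$ is a \emph{Maharam algebra}, that is, a complete algebra with a strictly positive continuous submeasure. In this paper we ask how much of a measure algebra an atomless Maharam algebra has to contain. It turns out that it need not contain any atomless complete subalgebra except itself.

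Call a complete Boolean algebra \emph{simple} if it is atomless and has no proper atomless complete subalgebra. Our main result, Theorem \ref{main}, says that \emph{there are simple Maharam algebras $\B_z$, $z\in 2^\omega$, no two of which have isomorphic non-zero principal ideals}. We have four reasons for being interested in such algebras.

The first is the problem of von Neumann and Maharam \cite{Mah}. Talagrand \cite{Tal} solved it by constructing a Maharam algebra which is not a measure algebra, and Perovi\'c and Veli\v{c}kovi\'c \cite{PV} later found examples of arbitrarily high countable exhaustivity rank. These results leave open whether every atomless Maharam algebra at least \emph{contains} an atomless measure algebra as a complete subalgebra, or adds a random real; see \cite{FV}, \cite{Vel09}. Some resemblance to random forcing does persist in general: every atomless Maharam algebra adds a splitting real \cite{Vel05}, and the product of any two adds a Cohen real \cite{FV}. By Corollary \ref{prikry}, the algebras $\B_z$ add no random reals.

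The second is \emph{the Prikry problem}: is it consistent that every non-trivial ccc forcing adds a Cohen real or a random real (see \cite{Vel02}, \cite{Vel05})? Counterexamples were known under extra hypotheses, such as the existence of a Suslin tree or of a nowhere dense ultrafilter \cite{BS}. In the other direction, Shelah \cite{She} proved that a Suslin ccc forcing which adds an unbounded real adds a Cohen real. Corollary \ref{prikry} answers Prikry's question negatively. The forcing is Borel, so the random counterpart of Shelah's theorem fails as well. Nor can the dichotomy be repaired by adding fewer than $\mathfrak{c}$ further ccc forcing notions to the list (Corollary \ref{basis}).

The third comes from minimal extensions. Sacks forcing \cite{Sac} adds a real of minimal degree, and Jech and Shelah \cite{JS} constructed a simple complete Boolean algebra in ZFC. These examples are not ccc. With additional axioms there are ccc examples, see Jensen \cite{Jen}, Jech \cite{Jec74}, and Judah and Shelah \cite{JuS}, but we know of no earlier one in ZFC. Each $\B_z$ is ccc and gives a minimal extension (Corollary \ref{minimal}).

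The last one leads back to \cite{BNS}, where it is asked which properties of $\A$ and $\B$ make one kind of convergence of homomorphisms imply another. If $\B$ is the Lebesgue measure algebra, then every infinite $\A$ admits a sequence of homomorphisms into $\B$ which converges pointwise but not uniformly \cite{BNC}. For $\B=\B_z$ there is no such sequence as soon as $\A$ has the interpolation property (Theorem \ref{schur}). It follows that the theorem of Dow and Fremlin \cite{DF}, that random forcing adds no non-trivial convergent sequences to the Stone spaces of such algebras, holds also for $\B_z$.

Here is the idea of the construction. As in \cite{Tal}, a subset of $2^\omega$ is declared small if it has large holes in many disjoint intervals of coordinates. We let the meaning of ``many'' and ``large'' depend on the place in $2^\omega$, and we use very different scales in any two disjoint basic clopen sets $U$ and $U'$. Inside an arbitrary atomless subalgebra, repeated halving then produces sets which are extremely small in $U$ but still count as large holes in $U'$. A moderate number of them cover almost all of $U'$ and almost nothing of $U$. So the subalgebra separates $U$ from $U'$, and hence it is the whole algebra.

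\medskip

The paper is organized as follows. Section \ref{sec-ack} lists the ideas we borrow and Section \ref{sec-not} fixes the notation. In Section \ref{sec-sieves} we construct the submeasures. In Section \ref{sec-functions} we show that, with respect to them, every Borel function is essentially one-to-one outside countably many fibres. Section \ref{sec-prikry} contains the main theorem and its consequences for forcing, and Section \ref{sec-hom} deals with sequences of homomorphisms. We finish with some questions.

\section{Acknowledgements}\label{sec-ack}

Section \ref{sec-sieves} owes its plan to Talagrand \cite{Tal}, who built on work of Roberts \cite{Rob} and Farah \cite{Far}. From these papers come the covers by weighted thin sets, the measuring of holes by the submeasure of the next level, the selection of disjoint intervals (Lemma \ref{selection}), and the scheme of the proofs of non-triviality and exhaustivity. We make three changes. The total masses of our auxiliary submeasures grow very fast instead of staying bounded. Each level is confined to a single basic clopen set. Finally, a recursion on the length of intervals replaces the passage to a limit along an ultrafilter. Because of these changes we give all proofs.

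Obtaining simplicity from different rates of growth at different nodes of a tree is in the spirit of \cite{JS}. Lemma \ref{halving} is the known Borsuk--Ulam argument for the Hobby--Rice theorem \cite{HR} and for consensus halving \cite{SS}.

\section{Notations and terminology}\label{sec-not}

For $s\in2^{<\omega}$ we put $[s]=\{x\in2^\omega\colon s\subseteq x\}$, and for $R\subseteq 2^n$ we put $[R]=\bigcup_{s\in R}[s]$. \emph{The Cantor algebra} $\C$ consists of the clopen subsets of $2^\omega$, and $\C_n=\{[R]\colon R\subseteq2^n\}$. An interval $[a,b)$ with $a<b\le\infty$ is an interval of natural numbers, while $[0,1]$ is the real interval. For a non-zero element $b$ of a Boolean algebra $\B$ we write $\B\rest b$ for the algebra $\{c\in\B\colon c\le b\}$. The Stone space of $\A$ is denoted by $St(\A)$, and $\M$ is the Lebesgue measure algebra.

\subsection{Submeasures}
A \emph{submeasure} on a Boolean algebra is a monotone subadditive function $\theta$ with values in $[0,\infty)$ such that $\theta(0)=0$. It is \emph{exhaustive} if $\theta(A_n)\to0$ for every pairwise disjoint sequence $(A_n)$. A submeasure on a $\sigma$-complete algebra is \emph{continuous} if $\theta(A_n)\to0$ whenever $(A_n)$ decreases to $0$. A continuous submeasure is countably subadditive and exhaustive, so it is positive on only countably many members of any disjoint family. Moreover, $\theta(A_n\triangle A)\to0$ whenever $(A_n)$ \emph{converges algebraically} to $A$, i.e. $\liminf A_n=\limsup A_n=A$. A submeasure on the Borel sets of a Polish space is \emph{diffuse} if it vanishes on singletons.

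If $\theta$ is a non-zero continuous submeasure on the Borel subsets of $2^\omega$, then the algebra $\B$ of Borel sets modulo $\theta$-null sets is a Maharam algebra. In particular it is complete, ccc and weakly distributive, so as a forcing it is $\omega^\omega$-bounding (see \cite[\S393]{Fre}, \cite{Vel09}). It carries the metric $\theta(a\triangle b)$. The class of a Borel set $Y$ in $\B$ is denoted by $Y^\bullet$.

\subsection{Homomorphisms}
Let $\B$ and $\theta$ be as above. If $\A$ is countable, then every homomorphism $\varphi\colon\A\to\B\rest b$ is \emph{represented} by a Borel function $f\colon2^\omega\to St(\A)$, in the sense that $\varphi(A)=b\wedge f^{-1}[A]^\bullet$ for $A\in\A$. To see this, choose Borel representatives of the values of $\varphi$ and discard a null set outside which they respect the Boolean operations.

Following \cite{BNS}, we say that homomorphisms $\varphi_n\colon\A\to\B$ converge to $\varphi$ \emph{pointwise} if $\theta(\varphi_n(A)\triangle\varphi(A))\to0$ for every $A\in\A$, and \emph{uniformly} if this convergence is uniform in $A$.

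We use the Lusin--Suslin theorem without mention: a one-to-one Borel image of a Borel set is Borel.

\section{Sieves and submeasures}\label{sec-sieves}

\subsection{Weights and levels}
Put $N_0=2$ and, for $k\ge1$,
\[
L_k=2^{N_{k-1}+1},\qquad \eps_k=\frac{2^{-k}}{N_{k-1}},\qquad t_k=\frac{L_k}{\eps_k},\qquad N_k=40\,t_k^4 .
\]
Then $(L_k)$, $(t_k)$ and $(N_k)$ are increasing sequences of integers, $L_1=8$, and $L_k\le t_k$. For $n\ge1$ let
\[
w_k(n)=\eps_k\cdot\max\{1,N_k/n\}.
\]
These functions have the following properties.
\begin{itemize}
\item[(W1)] $w_k(n)\ge\eps_k$, with equality when $n\ge N_k$.
\item[(W2)] If $c\ge1$ and $n'\ge n/c$, then $w_k(n')\le c\,w_k(n)$.
\item[(W3)] If $j\ge k$ and $w_j(n)\le L_k$, then $n\ge40\,t_k^3$.
\end{itemize}
The first two are clear. For the third, note that $n\ge\eps_jN_j/L_j=40\,t_j^3$.

For $z\in2^\omega$ and $u\in2^n$, \emph{the level} $\ell_z(u)$ is the integer with binary expansion $1^\frown(z\rest n)^\frown u$. The function $\ell_z$ is one-to-one. If $|u|<|v|$, then $\ell_z(u)<\ell_{z'}(v)$ for all $z,z'$. Since $\ell_z(u)\ge4^{|u|}$, we have
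\begin{equation}\label{levelsum}
\sum_{u\in2^n}2^{-\ell_z(u)}\le2^{-n}.
\end{equation}
For the rest of this section we fix $z$ and write $\ell$ for $\ell_z$.

\subsection{Sieves}
The next two notions are defined simultaneously.

\begin{df}\label{sieve}
(a) A \emph{sieve} is a triple $S=(u,W,X)$, where $u\in2^{<\omega}$, $W$ is a non-empty finite family of pairwise disjoint finite subintervals of $[\,|u|,\infty)$, and $X$ is a clopen subset of $[u]$ which is $u$-porous in every $J\in W$. The members of $W$ are \emph{the windows} of $S$. \emph{The level} of $S$ is $\ell(u)$ and its \emph{weight} is $w(S)=w_{\ell(u)}(|W|)$. The sieve \emph{lives in} an interval $I$ if all its windows are contained in $I$. A family of sieves \emph{covers} a set if their third coordinates do, and its weight is the sum of their weights.

(b) Let $|u|\le a<b<\infty$. A clopen set $X\subseteq[u]$ is \emph{$u$-porous in} $[a,b)$ if, for every $s\in2^a$ extending $u$, \emph{the hole}
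\[
H(X,s,b)=\bigcup\big\{[r]\colon\ s\subseteq r\in2^b,\ [r]\cap X=\emptyset\big\}
\]
is not covered by any finite family of weight at most $1$ consisting of sieves of levels $>\ell(u)$ which live in $[a,b)$.
\end{df}

This is a legitimate recursion on $b-a$. Indeed, by (W3) a sieve of weight at most $1$ has at least two windows, so (b) refers only to porosity in intervals shorter than $[a,b)$.

We write $S=(u_S,W_S,X_S)$. A clopen subset of a set which is $u$-porous in $J$ is again $u$-porous in $J$, as its holes are larger. Suppose that $\emptyset\ne W'\subseteq W_S$, that $[a,b)$ is the last interval in $W'$, and that $X'$ is the least set in $\C_b$ containing $X_S$. Then $X'\subseteq[u_S]$, and $X'$ has the same holes as $X_S$ in the intervals from $W'$. Hence $(u_S,W',X')$ is a sieve. We call it \emph{the restriction} of $S$ to $W'$.

For $k\ge1$, $a\in\omega$ and $Y\subseteq2^\omega$, let $\nu_{k,a}(Y)$ be the infimum of the weights of countable families which cover $Y$ and consist of sieves of levels $\ge k$ living in $[a,\infty)$. This function of $Y$ is monotone and countably subadditive, and it increases with $k$ and $a$. For compact $Y$ it is enough to use finite families. We put
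\[
\nu=\nu_{1,0}\qquad\text{and}\qquad\theta_{u,s}(Y)=\nu_{\ell(u)+1,|s|}(Y\cap[s])\quad\text{for }u\subseteq s .
\]
The following is immediate from Definition \ref{sieve}(b).

\begin{fact}\label{holes}
Let $a\ge|u|$. Suppose that for every $s\in2^a$ extending $u$ we are given a clopen set $H_s\subseteq[s]$ with $\theta_{u,s}(H_s)>1$. Then $[u]\setminus\bigcup_sH_s$ is $u$-porous in $[a,b)$ for all sufficiently large $b$.
\end{fact}

The goal of this section is the next theorem. We prove it in several steps.

\begin{thm}\label{submeasure}
Let $k\ge1$ and $a\in\omega$. On the Borel sets, $\nu_{k,a}$ is a diffuse continuous submeasure, and $\nu_{k,a}([s])\ge L_k$ for every $s\in2^a$. For every Borel set $Y$ and $\eta>0$ there is $C\in\C$ with $\nu_{k,a}(Y\triangle C)<\eta$.
\end{thm}

\subsection{The lower estimate}

\begin{lem}\label{selection}
Suppose that each of $W_1,\dots,W_t$ is a finite family of at least $t$ pairwise disjoint finite intervals. Then there are pairwise disjoint $J_1\in W_1,\dots,J_t\in W_t$.
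\end{lem}

\begin{proof}
Among all the intervals take one, say $[a,b)\in W_i$, with the least right end, and let it be $J_i$. In each of the other families at most one interval starts before $b$, since such an interval contains $b-1$. Delete these intervals and the family $W_i$, and continue by induction.
\end{proof}

\begin{prop}\label{lower}
Let $s\in2^a$. No finite family of weight at most $L_k$, consisting of sieves of levels $\ge k$ which live in $[a,\infty)$, covers $[s]$.
\end{prop}

\begin{proof}
Fix $p$ and consider only families whose levels are at most $p$. We argue by downward induction on $k$, for all $s$ at once. For $k>p$ the family is empty. Assume the statement for $k+1$ and let $\F$ be a non-empty family as in the statement for $k$. Let $\F_0$ consist of its members of level $k$, let $\F_1=\F\setminus\F_0$, and write $t=t_k$. By (W1) we have $|\F_0|\le t$. By (W3) every member of $\F$ has at least $40t^3$ windows.

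We first choose one window for each member of $\F_0$. For an interval $J$ put
\[
W_S(J)=\{I\in W_S\colon I\subseteq J\},\qquad \mu(J)=\sum_{S\in\F_1}w(S)\frac{|W_S(J)|}{|W_S|}.
\]
Call $J$ \emph{light} if $36t^2\mu(J)\le1$. The values of $\mu$ on pairwise disjoint intervals add up to at most $L_k\le t$. So a sieve has at most $36t^3$ windows which are not light, and each member of $\F_0$ has at least $t$ light windows. By Lemma \ref{selection} there are pairwise disjoint light windows $J_S\in W_S$, $S\in\F_0$.

Choose a finite $b$ such that all members of $\F$ live in $[a,b)$. The intervals $J_S$, together with the maximal intervals of the rest of $[a,b)$, divide $[a,b)$ into at most $2t+1\le3t$ \emph{segments}. Let $S\in\F_1$. At most $2t$ windows of $S$, and so at most half of them, meet more than one segment. Therefore we can assign $S$ to a segment $I$ with $|W_S(I)|\ge|W_S|/6t$. By (W2), the restriction of $S$ to $W_S(I)$ has weight at most
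\[
6t\,w(S)\le36t^2\,w(S)\frac{|W_S(I)|}{|W_S|}.
\]
Let $\mathcal{G}_I$ be the family of these restrictions for all $S$ assigned to $I$. Its members have levels in $[k+1,p+1)$ and live in $I$. Its weight is at most $6tL_k\le N_k\le L_{k+1}$, and it is at most $1$ if $I$ is light.

Let $I=[c,d)$ be a segment and $r\in2^c$. We claim that $r$ has an extension $r'\in2^d$ such that $[r']$ misses the sets of all sieves from $\mathcal{G}_I$ and, if $I=J_S$ for some $S\in\F_0$, also misses $X_S$. The sets of the sieves from $\mathcal{G}_I$ belong to $\C_d$. If $I=J_S$ and $u_S\subseteq r$, then by porosity $\mathcal{G}_I$ does not cover the hole $H(X_S,r,d)$, and this gives $r'$. In all other cases the inductive hypothesis says that $\mathcal{G}_I$ does not cover $[r]$, and this gives $r'$. Note here that if $I=J_S$ and $u_S\not\subseteq r$, then $[r]$ already misses $X_S$, because $|u_S|\le c$.

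Starting from $s$, apply the claim to the segments from left to right. We obtain a basic clopen subset of $[s]$ which misses $X_S$ for every $S\in\F$.
\end{proof}

\begin{cor}\label{mass}
If $u\subseteq s$, then $\theta_{u,s}(2^\omega)\ge L_{\ell(u^\frown0)}\ge8$.
\end{cor}

\begin{proof}
If a sieve $S$ has level $>\ell(u)$ and $X_S$ meets $[u]$, then $u_S$ properly extends $u$. Hence its level is at least $\ell(u^\frown0)$, and Proposition \ref{lower} applies.
\end{proof}

\subsection{Exhaustivity}

\begin{lem}\label{covering}
Let $\theta=\nu_{k,a}$ and let $U_0\subseteq U_1\subseteq\cdots$ be clopen sets with $\theta(U_i)\le1$. For every $\eta>0$ there is a clopen set $C$ such that $\theta(C)\le6$ and $\theta(U_i\setminus C)\le\eta$ for all $i$.
\end{lem}

\begin{proof}
Cover $U_i$ by a finite family $\F_i$ of weight at most $2$, consisting of sieves of levels $\ge k$ which live in $[a,\infty)$. By (W3) each $S\in\F_i$ has at least two windows. Let $S^-$ be the restriction of $S$ to its first $\lceil|W_S|/2\rceil$ windows and $S^+$ its restriction to the others. By (W2) both have weight at most $3w(S)$. Let $c(S)$ be the right end of the last window of $S^-$. Then $X_{S^-}\in\C_{c(S)}$ and $S^+$ lives in $[c(S),\infty)$. Put
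\[
C_{i,n}=\bigcup\{X_{S^-}\colon S\in\F_i,\ c(S)\le n\},\qquad
\alpha_{i,n}=\sum_{S\in\F_i,\ c(S)\le n}w(S).
\]
Then $C_{i,n}\in\C_n$, and for $n\le n'$ we have
\begin{equation}\label{cauchy}
\theta(C_{i,n})\le6,\qquad\theta(C_{i,n'}\setminus C_{i,n})\le3(\alpha_{i,n'}-\alpha_{i,n}).
\end{equation}

If $r\in2^n$ and $[r]\subseteq U_i$, then $[r]\subseteq C_{i,n}$. Otherwise $[r]$ would miss $C_{i,n}$, so it would be covered by the sieves $S^+$ with $S\in\F_i$ and $c(S)>n$. These live in $[n,\infty)$ and have total weight at most $6<L_1$, contrary to Proposition \ref{lower}.

By a diagonal argument there is an infinite set of indices $i$ along which, for every $n$, the sets $C_{i,n}$ are eventually equal to some $C_n$ and the numbers $\alpha_{i,n}$ converge to some $\alpha_n$. The sequence $(\alpha_n)$ is non-decreasing and bounded by $2$, and \eqref{cauchy} holds for $C_n$ and $\alpha_n$. As $(U_i)$ is increasing, the previous paragraph shows that $U_i\subseteq C_n$ whenever $U_i\in\C_n$. So we may take $C=C_m$, where $m$ satisfies $3(\sup_n\alpha_n-\alpha_m)\le\eta$.
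\end{proof}

\begin{prop}\label{exhaustive}
If $(E_i)$ is a sequence of pairwise disjoint clopen sets, then $\nu_{k,a}(E_i)\to0$.
\end{prop}

\begin{proof}
Fix $u$ with $|u|\ge a$ and $\ell(u)\ge k$. By \eqref{levelsum} it suffices to prove that
\begin{equation}\label{local}
\limsup_{i}\nu_{k,a}(E_i\cap[u])\le\eps_{\ell(u)},
\end{equation}
since we can then sum over $u\in2^n$ and let $n\to\infty$.

Let $\eta>0$ and $m\ge|u|$. For every $s\in2^m$ extending $u$ there is a clopen set $H_s\subseteq[s]$ such that
\[
\theta_{u,s}(H_s)>1\quad\text{and}\quad\theta_{u,s}(E_i\cap H_s)\le2^{-m}\eta\ \text{ for almost all }i.
\]
Indeed, let $U_i=[s]\cap(E_0\cup\dots\cup E_i)$. If $\theta_{u,s}(U_i)>1$ for some $i$, take $H_s=U_i$. If not, apply Lemma \ref{covering} to $\nu_{\ell(u)+1,m}$ and $2^{-m}\eta$, and take $H_s=[s]\setminus C$. Then $\theta_{u,s}(H_s)\ge8-6$ by Corollary \ref{mass}.

By Fact \ref{holes}, the set $X=[u]\setminus\bigcup_sH_s$ is $u$-porous in $[m,m')$ for some $m'>m$. Since $\nu_{k,a}\le\nu_{\ell(u)+1,m}$, we have $\nu_{k,a}\big((E_i\cap[u])\setminus X\big)\le\eta$ for almost all $i$.

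Perform this step $N=N_{\ell(u)}$ times, starting each time from the end of the previous interval. The intersection of the $N$ sets obtained is the set of a sieve of level $\ell(u)$ with $N$ windows, living in $[a,\infty)$. Its weight is $\eps_{\ell(u)}$. Thus $\nu_{k,a}(E_i\cap[u])\le\eps_{\ell(u)}+N\eta$ for almost all $i$, and \eqref{local} follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{submeasure}}]
Write $\theta=\nu_{k,a}$. The lower bound is Proposition \ref{lower}.

Let $x\in2^\omega$, and let $u\subseteq r\subseteq x$ satisfy $|u|\ge a$, $\ell(u)\ge k$ and $|r|=|u|+N_{\ell(u)}$. The set $[r]$ is $u$-porous in $[i,i+1)$ for $|u|\le i<|r|$, because its holes are non-empty and no sieve of weight at most $1$ lives in a one-point interval. Hence $\theta([r])\le\eps_{\ell(u)}$. It follows that $\theta$ vanishes on singletons and, by compactness, that it is finite.

Let $\Sigma$ be the algebra of all $Y\subseteq2^\omega$ with $\inf_{C\in\C}\theta(Y\triangle C)=0$. Then $\theta$ is exhaustive on $\Sigma$. Indeed, for pairwise disjoint $Y_i\in\Sigma$ and $\eta>0$ choose $C_i\in\C$ with $\sum_i\theta(Y_i\triangle C_i)<\eta$. We have
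\[
Y_i\subseteq\Big(C_i\setminus\bigcup_{j<i}C_j\Big)\cup\bigcup_{j\le i}(Y_j\triangle C_j),
\]
so $\limsup_i\theta(Y_i)\le\eta$ by Proposition \ref{exhaustive}.

Now let $(Y_n)$ be an increasing sequence in $\Sigma$ with union $Y$. By exhaustivity it is a Cauchy sequence, so it has a subsequence with $\theta(Y_{n_{j+1}}\setminus Y_{n_j})\le2^{-j}$. By countable subadditivity $\theta(Y\setminus Y_n)\to0$, and therefore $Y\in\Sigma$. So $\Sigma$ contains the Borel sets and $\theta$ is continuous on it.
\end{proof}

\begin{cor}\label{regular}
Let $\eta>0$. Every Borel set $Y$ contains a compact set $F$ with $\nu(Y\setminus F)<\eta$. Given a Borel function from $2^\omega$ into the Stone space of a countable algebra, we may choose $F$ so that the function is continuous on $F$.
\end{cor}

\begin{proof}
Covers by sieves are open. Hence, by Theorem \ref{submeasure}, countably many given Borel sets agree with clopen sets outside a single open set $O$ with $\nu(O)<\eta$. Apply this to $Y$ and to the preimages of the clopen sets, and put $F=Y\setminus O$.
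\end{proof}

\section{Borel functions}\label{sec-functions}

From now on we show the dependence on $z$ by writing $\nu^z$, $\nu^z_{k,a}$ and $\theta^z_{u,s}$. The main result of this section is the following.

\begin{thm}\label{injective}
Let $f$ and $g$ be Borel functions from $2^\omega$ into a Polish space, and let $z\in2^\omega$.
\begin{enumerate}
\item There are a countable set $Q$ and a $\nu^z$-null Borel set $Z$ such that $f$ is one-to-one on $2^\omega\setminus(Z\cup f^{-1}[Q])$.
\item If $z'\ne z$, then there are a $\nu^z$-null Borel set $Z$ and a $\nu^{z'}$-null Borel set $Z'$ such that $f[2^\omega\setminus Z]\cap g[2^\omega\setminus Z']$ is countable.
\end{enumerate}
\end{thm}

Porosity asks for a large hole in each of very many sets $[s]$ at once. So we need to split many submeasures simultaneously, with a loss which does not depend on their number.

\begin{lem}\label{halving}
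Let $\rho_1,\dots,\rho_m$ be diffuse continuous submeasures on the Borel subsets of $[0,1]$. There is a Borel set $D$ such that, for every $i$, both $\rho_i(D)$ and $\rho_i([0,1]\setminus D)$ are at least $\rho_i([0,1])/2$.
\end{lem}

\begin{proof}
For $x=(x_0,\dots,x_m)$ in the unit sphere of $\mathbb{R}^{m+1}$, cut $[0,1]$ into consecutive intervals of lengths $x_0^2,\dots,x_m^2$. Let $D(x)$ be the union of those with $x_j>0$, taken without their endpoints. The sets $D(x)$ and $D(-x)$ are disjoint and cover all but finitely many points of $[0,1]$.

Every point has neighbourhoods of arbitrarily small submeasure $\rho_i$. By compactness, $\rho_i$ is uniformly small on short intervals. If $y$ is close to $x$, then $D(x)\triangle D(y)$ is covered by $2(m+1)$ short intervals. Hence the map $x\mapsto(\rho_i(D(x)))_{i=1}^m$ is continuous. By the Borsuk--Ulam theorem there is $x$ with $\rho_i(D(x))=\rho_i(D(-x))$ for all $i$. By subadditivity $D=D(x)$ is as required.
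\end{proof}

Let $\emptyset\ne R\subseteq2^n$ and $a\ge n$. A Borel set $Y\subseteq2^\omega$ is \emph{$(z,R,a)$-thin} if $\theta^z_{v,s}(2^\omega\setminus Y)>1$ whenever $v\in R$ and $v\subseteq s\in2^a$.

\begin{lem}\label{thin}
If $Y$ is $(z,R,a)$-thin and $\eta>0$, then there are $b>a$ and a clopen set $X$ such that $\nu^z\big((Y\cap[R])\setminus X\big)\le\eta$ and $X\cap[v]$ is $v$-porous in $[a,b)$, with respect to $z$, for every $v\in R$.
\end{lem}

\begin{proof}
Let $v\in R$ and $v\subseteq s\in2^a$. By Theorem \ref{submeasure} we can approximate $[s]\setminus Y$ by a clopen set $H_s\subseteq[s]$ so well that $\theta^z_{v,s}(H_s)>1$ and $\theta^z_{v,s}(H_s\cap Y)\le2^{-a}\eta$. Put $X=[R]\setminus\bigcup_sH_s$ and use Fact \ref{holes}.
\end{proof}

Call a Borel function $f\colon2^\omega\to[0,1]$ \emph{$z$-diffuse} if its fibres are $\nu^z_{k,a}$-null for all $k$ and $a$. In this case every $\theta^z_{v,s}\circ f^{-1}$ is a diffuse continuous submeasure on $[0,1]$.

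\begin{lem}\label{smalllarge}
Let $f$ be $z$-diffuse, let $\emptyset\ne R\subseteq2^n$, and let $M\ge N_{\ell_z(v)}$ for all $v\in R$. For any diffuse continuous submeasures $\rho_1,\dots,\rho_m$ on $[0,1]$ there is a Borel set $D\subseteq[0,1]$ such that
\[
\nu^z\big([R]\cap f^{-1}[D]\big)\le2\sum_{v\in R}\eps_{\ell_z(v)}
\quad\text{and}\quad
\rho_i(D)\ge2^{-M}\rho_i([0,1])\ \text{ for all }i.
\]
\end{lem}

\begin{proof}
Put $\sigma=\sum_{v\in R}\eps_{\ell_z(v)}$ and $a_0=n$. For $j<M$ we define $D_j$, $X_j$ and $a_{j+1}$ recursively. Let $D_j$ be given by Lemma \ref{halving} applied to the submeasures
\[
E\mapsto\rho_i\Big(E\cap\bigcap_{l<j}D_l\Big)\quad(1\le i\le m)
\qquad\text{and}\qquad
\theta^z_{v,s}\circ f^{-1}\quad(v\in R,\ v\subseteq s\in2^{a_j}).
\]
By Corollary \ref{mass} the set $f^{-1}[D_j]$ is $(z,R,a_j)$-thin. Let $a_{j+1}$ and $X_j$ be given for it by Lemma \ref{thin} with $\eta=\sigma/M$.

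The set $D=\bigcap_{j<M}D_j$ satisfies the required lower bounds. For $v\in R$, the set $[v]\cap\bigcap_{j<M}X_j$ with the windows $[a_j,a_{j+1})$ forms a sieve of weight $\eps_{\ell_z(v)}$. These sieves cover $[R]\cap f^{-1}[D]$ up to a set of submeasure at most $M\eta=\sigma$.
\end{proof}

The next proposition is the core of the argument, and it explains the choice of weights and levels.

\begin{prop}\label{singular}
Suppose that either $z=z'$ and $u<_{lex}u'$ are finite sequences of the same length, or $z<_{lex}z'$ and $u=u'=\emptyset$. Let $f$ be $z$-diffuse and let $g$ be $z'$-diffuse. Then there is a Borel set $D\subseteq[0,1]$ such that
\[
\nu^z\big([u]\cap f^{-1}[D]\big)=0\qquad\text{and}\qquad\nu^{z'}\big([u']\setminus g^{-1}[D]\big)=0 .
\]
\end{prop}

\begin{proof}
Take $n\ge|u|$, so large in the second case that $z\rest n\ne z'\rest n$. Put
\[
R=\{v\in2^{n+1}\colon u\subseteq v\},\qquad R'=\{v'\in2^n\colon u'\subseteq v'\}.
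\]
Let $k$ and $K$ be the least and the greatest value of $\ell_z$ on $R$. Comparing binary expansions, we see that
\[
\ell_{z'}(v')<k\le K<\ell_{z'}(v'{}^\frown0)\qquad\text{for all }v'\in R'.
\]
Put $N=N_{k-1}$, $M=N_K$ and $\sigma'=\sum_{v'\in R'}\eps_{\ell_{z'}(v')}$. By Corollary \ref{mass},
\[
\theta^{z'}_{v',s}(2^\omega)\ge L_{K+1}=2^{M+1}\qquad\text{whenever }v'\in R'\text{ and }v'\subseteq s.
\]

Let $a_0=n$. For $j<N$ we define $D_j$, $X_j$ and $a_{j+1}$ recursively. Apply Lemma \ref{smalllarge} to $f$, $R$, $M$ and the submeasures $\theta^{z'}_{v',s}\circ g^{-1}$, where $v'\in R'$ and $v'\subseteq s\in2^{a_j}$. We get a Borel set $D_j$ such that
\begin{equation}\label{tiny}
\nu^z\big([u]\cap f^{-1}[D_j]\big)\le2\sum_{v\in R}\eps_{\ell_z(v)}
\end{equation}
and $\theta^{z'}_{v',s}(g^{-1}[D_j])\ge2$ for all these $v'$ and $s$. So $2^\omega\setminus g^{-1}[D_j]$ is $(z',R',a_j)$-thin. Let $a_{j+1}$ and $X_j$ be given for this set by Lemma \ref{thin} with $\eta=\sigma'/N$.

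Put $E_n=\bigcup_{j<N}D_j$. For $v\in R$ we have $N\le N_{\ell_z(v)-1}$, and hence $N\eps_{\ell_z(v)}\le2^{-\ell_z(v)}$. So \eqref{tiny} and \eqref{levelsum} give
\[
\nu^z\big([u]\cap f^{-1}[E_n]\big)\le2^{-n}.
\]
For $v'\in R'$ we have $N\ge N_{\ell_{z'}(v')}$. Therefore $[v']\cap\bigcap_{j<N}X_j$ with the windows $[a_j,a_{j+1})$ forms a sieve, with respect to $z'$, of weight $\eps_{\ell_{z'}(v')}$. These sieves cover $[u']\setminus g^{-1}[E_n]$ up to a set of submeasure at most $N\eta=\sigma'$. Thus
\[
\nu^{z'}\big([u']\setminus g^{-1}[E_n]\big)\le2\sigma'\le2^{1-n}.
\]
Both bounds are summable in $n$, so $D=\limsup_nE_n$ is as required.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{injective}}]
Composing with a Borel injection, we may assume that $f$ and $g$ take values in $[0,1/2]$. Let $Q$ be the set of all $y$ such that $\nu^z_{k,a}(f^{-1}[\{y\}])>0$ for some $k$ and $a$. By Theorem \ref{submeasure} it is countable. Let $\tilde f$ agree with $f$ outside $f^{-1}[Q]$, and with a fixed Borel injection of $2^\omega$ into $(1/2,1]$ on $f^{-1}[Q]$. Then $\tilde f$ is $z$-diffuse.

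(1) For every pair $u<_{lex}u'$ of the same length apply Proposition \ref{singular} with both functions equal to $\tilde f$. Let $Z$ be the union of the countably many null sets obtained. Two distinct points outside $Z$ lie in $[u]$ and $[u']$ for one such pair, and the corresponding set $D$ separates their images under $\tilde f$. So $\tilde f$ is one-to-one outside $Z$.

(2) By symmetry we may assume that $z<_{lex}z'$. Define a countable set $Q'$ and a $z'$-diffuse function $\tilde g$ from $g$ in the same way. Proposition \ref{singular} gives null sets $Z$ and $Z'$ such that $\tilde f[2^\omega\setminus Z]$ and $\tilde g[2^\omega\setminus Z']$ are disjoint. Then $f[2^\omega\setminus Z]\cap g[2^\omega\setminus Z']\subseteq Q\cup Q'$.
\end{proof}

\section{The Prikry problem}\label{sec-prikry}

Let $\B_z$ be the algebra of Borel subsets of $2^\omega$ modulo $\nu^z$-null sets. By Theorem \ref{submeasure} it is a Maharam algebra, separable in its metric. It is atomless, because $2^\omega$ is a finite union of sets of arbitrarily small submeasure.

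\begin{thm}\label{main}
Let $z\in2^\omega$ and $0\ne b\in\B_z$.
\begin{enumerate}
\item The only atomless complete subalgebra of $\B_z\rest b$ is $\B_z\rest b$ itself. In particular, $\B_z$ is a simple Maharam algebra.
\item If $z'\ne z$ and $0\ne b'\in\B_{z'}$, then $\B_z\rest b$ and $\B_{z'}\rest b'$ are not isomorphic.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\A$ be an atomless complete subalgebra of $\B_z\rest b$. Choose Borel sets $A_n$ whose classes form a metrically dense subset of $\A$, and define $f\colon2^\omega\to2^\omega$ by $f(x)=(\chi_{A_n}(x))_{n\in\omega}$. Then $b\wedge f^{-1}[D]^\bullet\in\A$ for every Borel set $D$.

Let $c=b\wedge f^{-1}[\{y\}]^\bullet$ for some $y$. The set of all $a$ such that $c\le a$ or $c\wedge a=0$ is metrically closed and contains every $A_n^\bullet$, so it contains $\A$. Since $c\in\A$ and $\A$ has no atoms, $c=0$.

It now follows from Theorem \ref{injective}(1) that $f$ is one-to-one on some Borel set $B$ with $B^\bullet=b$. For every Borel set $Y\subseteq B$ the set $D=f[Y]$ is Borel and $Y=B\cap f^{-1}[D]$. Hence $Y^\bullet\in\A$.

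(2) Suppose that $h\colon\B_z\rest b\to\B_{z'}\rest b'$ is an isomorphism. Let a Borel function $g\colon2^\omega\to2^\omega$ represent the homomorphism $A\mapsto h(b\wedge A^\bullet)$ defined on $\C$. The equality $h(b\wedge A^\bullet)=b'\wedge g^{-1}[A]^\bullet$ then holds for all Borel sets $A$, as both sides preserve complements and countable unions. By Theorem \ref{injective}(2), applied to the identity and $g$, there is a $\nu^z$-null Borel set $A$ which contains $g(x)$ for $\nu^{z'}$-almost every $x$. For this $A$ the equality reads $0=b'$, a contradiction.
\end{proof}

As a forcing, $\B_z$ has a simple description. Let $\mathbb{P}_z$ be the set of compact $F\subseteq2^\omega$ with $\nu^z(F)>0$, ordered by inclusion. By Corollary \ref{regular} it is forcing equivalent to $\B_z$. By continuity, $\nu^z(F)$ is the infimum of $\nu^z(C)$ over clopen $C\supseteq F$, so it is a Borel function of $F$. Two conditions are compatible exactly when $\nu^z(F\cap F')>0$. Hence the set $\mathbb{P}_z$, its order and its incompatibility relation are Borel.

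\begin{cor}\label{minimal}
There is a Borel ccc $\omega^\omega$-bounding forcing which adds a real of minimal degree. More precisely, if $G$ is $\B_z$-generic over $V$, then $V[G]=V[x]$ for a real $x\notin V$, and for every set of ordinals $Y\in V[G]$ either $Y\in V$ or $V[Y]=V[G]$.
\end{cor}

\begin{proof}
The algebra $\B_z$ is atomless and is generated by the classes of clopen sets, which gives $x$. We have $V[Y]=V[G\cap\A]$ for some complete subalgebra $\A\in V$ of $\B_z$ (see \cite[Chapter 15]{Jec03}). If $G$ contains an atom of $\A$, then $V[Y]=V$. Otherwise $G$ contains the complement $b$ of the join of all atoms of $\A$. By Theorem \ref{main}(1) we have $\A\rest b=\B_z\rest b$, and so $V[Y]=V[G]$.
\end{proof}

\begin{cor}\label{prikry}
The ccc forcing $\B_z$ adds neither Cohen reals nor random reals. In particular, $\M$ does not embed as a complete subalgebra into any $\B_z\rest b$.
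\end{cor}

\begin{proof}
Suppose that $r\in V[G]$ is a Cohen or a random real over $V$. Let $r_0$ and $r_1$ consist of its even and its odd digits. Then $r_0\notin V$ and $r_1\notin V[r_0]$, which contradicts Corollary \ref{minimal}.
\end{proof}

Let us call a family $\mathcal{K}$ of atomless ccc complete Boolean algebras a \emph{basis} for a class of algebras if, for every $\B$ in the class, some $\A\rest a$ with $\A\in\mathcal{K}$ embeds as a complete subalgebra into some $\B\rest b$. Equivalently, below some condition $\B$ adds a generic filter for a member of $\mathcal{K}$. Prikry asked whether the Cohen and random algebras can form a basis for the atomless ccc algebras.

\begin{cor}\label{basis}
Every basis for the atomless Maharam algebras has cardinality at least $\mathfrak{c}$.
\end{cor}

\begin{proof}
By Theorem \ref{main}(1), for every $z$ there are $\A_z\in\mathcal{K}$ and a non-zero $a_z\in\A_z$ such that $\A_z\rest a_z$ is isomorphic to some $\B_z\rest b$. If $z\ne z'$ and $\A_z=\A_{z'}$, then $a_z\wedge a_{z'}=0$ by Theorem \ref{main}(2). By the ccc, the map $z\mapsto\A_z$ is countable-to-one.
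\end{proof}

\section{Sequences of homomorphisms}\label{sec-hom}

Fix $z$ and write $\B=\B_z$ and $\nu=\nu^z$. An algebra $\A$ has \emph{the interpolation property} if, whenever $A_n\le B_m$ for all $n,m\in\omega$, some element of $\A$ lies above all $A_n$ and below all $B_m$. Examples are the $\sigma$-complete algebras and $\mathcal{P}(\omega)/Fin$. For homomorphisms $\varphi,\psi\colon\A\to\B$ put
\[
\Delta(\varphi,\psi)=\bigvee_{A\in\A}\varphi(A)\triangle\psi(A).
\]
This is the Boolean value of the statement that the ultrafilters named by $\varphi$ and $\psi$ are different.

The automorphisms of $\M$ which flip the $n$-th coordinate of $2^\omega$ converge to the identity pointwise but not uniformly \cite{BNS}. Nothing of this kind happens in $\B$.

\begin{thm}\label{schur}
Suppose that $\A$ has the interpolation property and that homomorphisms $\varphi_n\colon\A\to\B$ converge pointwise to $\varphi$. Then $\nu(\Delta(\varphi_n,\varphi))\to0$. In particular, $(\varphi_n)$ converges uniformly.
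\end{thm}

\begin{lem}\label{rigid}
Let $Y\subseteq2^\omega$ be Borel and let $h\colon Y\to2^\omega$ be a Borel function without fixed points. There is a null Borel set $Z$ such that $h[Y\setminus Z]\subseteq Z$.
\end{lem}

\begin{proof}
The set $Y$ is the union of the countably many sets $\{y\in Y\cap[u]\colon h(y)\notin[u]\}$. So we may assume that $h[Y]\cap Y=\emptyset$. Let $f$ be equal to $h$ on $Y$ and to the identity elsewhere, and take $Q$ and $Z$ from Theorem \ref{injective}(1). For $y\in Y$ we have $f(y)=h(y)=f(h(y))$. Hence $y\in Z$ or $h(y)\in Z\cup Q$, and the null set $Z\cup Q$ is as required.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{schur}}]
Suppose that the conclusion fails. Passing to a subsequence, we have $\nu(\Delta(\varphi_n,\varphi))>\eta>0$ for all $n$. By the ccc there is a countable subalgebra $\A_0$ of $\A$ over which all the joins $\Delta(\varphi_n,\varphi)$ are attained. Let $f,f_n\colon2^\omega\to St(\A_0)$ represent $\varphi$ and $\varphi_n$ on $\A_0$. Then $\Delta(\varphi_n,\varphi)$ is the class of $Y_n=\{y\colon f_n(y)\ne f(y)\}$.

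By Theorem \ref{injective}(1), up to a null set $2^\omega$ is a countable union of Borel sets $P$ on each of which $f$ is constant or one-to-one. We may arrange that
\begin{equation}\label{avoid}
f_n[P\cap Y_n]\cap f[P]=\emptyset\qquad\text{for all }n.
\end{equation}
This is automatic if $f$ is constant on $P$. If $f$ is one-to-one on $P$, apply Lemma \ref{rigid} to the functions $(f\rest P)^{-1}\circ f_n$, defined on $P\cap Y_n\cap f_n^{-1}[f[P]]$, and remove the resulting null sets from $P$.

By Corollary \ref{regular}, up to a set of submeasure less than $\eta/2$ the space $2^\omega$ is a finite union of compact sets $F$, each contained in one of the sets $P$ and such that $f\rest F$ is continuous. Passing to a subsequence again, we find one such $F$ and $\delta>0$ with $\nu(F\cap Y_n)>\delta$ for all $n$.

Write the open set $St(\A_0)\setminus f[F]$ as an increasing union of clopen sets $O_i\in\A_0$. By \eqref{avoid}, for each $n$ we have $\nu(F^\bullet\wedge\varphi_n(O_i))>\delta$ for all large $i$. For each $i$ we have $F^\bullet\wedge\varphi(O_i)=0$, and so $\lim_n\nu(F^\bullet\wedge\varphi_n(O_i))=0$. Thus we can choose increasing sequences $(n_j)$ and $(i_j)$ such that the pairwise disjoint elements $A_j=O_{i_{j+1}}\setminus O_{i_j}$ satisfy $\nu(\varphi_{n_j}(A_j))>\delta/2$.

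Split $\omega$ into infinite sets $I_m$, $m\in\omega$. By the interpolation property there are $B_m\in\A$ with $A_j\le B_m$ for $j\in I_m$ and $A_j\wedge B_m=0$ for $j\notin I_m$. Subtracting from each $B_m$ the earlier ones, we make them pairwise disjoint. Pointwise convergence along $(n_j)_{j\in I_m}$ gives $\nu(\varphi(B_m))\ge\delta/2$ for every $m$. This contradicts the exhaustivity of $\nu$.
\end{proof}

We obtain the counterpart of the theorem of Dow and Fremlin \cite{DF}.

\begin{cor}\label{dowfremlin}
If $\A$ has the interpolation property in $V$, then in $V^{\B}$ the space $St(\A)$ has no non-trivial convergent sequences.
\end{cor}

\begin{proof}
Suppose that $b\ne0$ forces that ultrafilters $\dot{\mathcal{U}}_n$ on $\A$ converge to $\dot{\mathcal{U}}$ and are all different from it. We may assume that the complement of $b$ forces all these ultrafilters to be equal. Put $\varphi_n(A)=\llbracket A\in\dot{\mathcal{U}}_n\rrbracket$ and $\varphi(A)=\llbracket A\in\dot{\mathcal{U}}\rrbracket$. For every $A$ the sequence $(\varphi_n(A))$ converges algebraically to $\varphi(A)$, so $(\varphi_n)$ converges pointwise to $\varphi$. But $\Delta(\varphi_n,\varphi)=b$ for all $n$, contrary to Theorem \ref{schur}.
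\end{proof}

\section{Open questions and problems}

The proof of Proposition \ref{singular} depends on the rapid growth of the masses $L_k$, so it does not apply to the submeasure of \cite{Tal}.

\begin{que}
Does Talagrand's original algebra add a random real?
\end{que}

Corollary \ref{basis} rules out a small basis, but not a basis which is easy to describe.

\begin{que}
Do $\M$ and the simple Maharam algebras together form a basis for the atomless Maharam algebras?
\end{que}

Sobota and Zdomskyy \cite{SZ} showed that adding a Cohen or a random real destroys the Grothendieck property of every infinite ground model algebra. Corollaries \ref{prikry} and \ref{dowfremlin} suggest the last question.

\begin{que}
Does $\mathcal{P}(\omega)\cap V$ have the Grothendieck property after forcing with $\B_z$?
\end{que}

\end{document}
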